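\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=1pt}

\title{Boundary Harnack principle on visibility domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a bounded domain in $\R^d$ with the capacity density condition satisfies the boundary Harnack principle for every uniformly elliptic operator in divergence form if and only if its quasihyperbolic quasi-geodesics have the visibility property. We also settle two borderline cases for the Laplacian: the principle can fail in a twisted H\"older domain of order $1/2$, and in a domain above the graph of a continuous function.
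\end{abstract}

\section{Introduction}

The \emph{boundary Harnack principle} (BHP) asserts that positive harmonic functions vanishing on a common portion of the boundary decay there at the same rate. Its validity depends on the domain, and a basic problem is to say for which domains it holds.

After the Lipschitz case \cite{Anc78,Dah77,Wu78}, a scale-invariant BHP was proved for NTA domains by Jerison and Kenig \cite{JK82} and for uniform domains by Aikawa \cite{Aik01}. Barlow and Murugan \cite{BM19} and A.~Chen \cite{Che24} showed that, on inner uniform and uniform domains respectively, it follows from the elliptic Harnack inequality. Hara \cite{Har26} recently treated $p$-harmonic functions on Euclidean uniform domains. The classical BHP, which asks for no scale invariance, holds much more widely. Bass and Burdzy \cite{BB91} proved it for twisted H\"older domains of order $\alpha>1/2$ and gave counterexamples for $\alpha<1/2$. Ba\~nuelos, Bass and Burdzy \cite{BBB91} proved it for H\"older domains. Aikawa obtained it under quasihyperbolic growth conditions \cite{Aik09}, and above graphs with modulus of continuity $(\log\frac1t)^{-s}$, $s>1$ \cite{Aik14}.

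The elliptic Harnack inequality is stable under bounded perturbation of the Dirichlet form \cite{BM18,BCM22}. The theorem of \cite{Che24} therefore says that on a uniform domain the geometry alone forces the BHP, whatever the coefficients are. This raises the question of exactly which domains have that property. For the scale-invariant BHP, uniformity is necessary among John domains with the capacity density condition \cite{Aik04}. For the classical BHP, the geometric conditions we know of are only sufficient.

Our main result answers the question for domains with the capacity density condition. Call $D$ a \emph{visibility domain} if quasihyperbolic quasi-geodesics of definite Euclidean size must return to a compact subset of $D$. Precise definitions are given in Sections \ref{s-op} and \ref{s-vis}.

\begin{theorem}\label{t-main}
Let $d\ge2$, and let $D\subset\R^d$ be a bounded domain satisfying the capacity density condition. The following are equivalent.
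\begin{enumerate}
\item $D$ is a visibility domain.
\item The BHP holds in $D$ for every uniformly elliptic operator $\Div(A\nabla\,\cdot\,)$.
\item The BHP holds in $D$ for every uniformly elliptic operator $\Div(a\nabla\,\cdot\,)$ with a scalar coefficient $a$.
\end{enumerate}
\end{theorem}

As an application, property (ii) is a quasiconformal invariant, although quasiconformal maps do not preserve this class of equations when $d\ge3$.

\begin{corollary}\label{c-qc}
Let $D,D'$ be as in Theorem \ref{t-main}, and suppose that some homeomorphism $\overline D\to\overline{D'}$ restricts to a quasiconformal map of $D$ onto $D'$. Then \textup{(ii)} holds for $D$ if and only if it holds for $D'$.
\end{corollary}

The obstruction in Theorem \ref{t-main} is a long channel that is easier to follow than to leave. Such channels can defeat the Laplacian itself at the endpoints of the ranges in \cite{BB91} and \cite{Aik14}. To our knowledge both cases were open.

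\begin{theorem}\label{t-ex}
The BHP for the Laplacian fails in
\begin{enumerate}
\item a twisted H\"older domain of order $1/2$ in $\R^3$;
\item a bounded domain in $\R^3$ that is locally the region above the graph of a function with modulus of continuity $C(\log\frac1t)^{-1}$.
\end{enumerate}
In both cases it fails for functions harmonic in all of $D$ and continuous on $\overline D$.
\end{theorem}

The sufficiency of visibility is proved by a Carleson-type iteration with a strong barrier in the spirit of Ancona \cite{Anc86}. We then pass from the Carleson estimate to the BHP, as Aikawa \cite{Aik08} did for the Laplacian. The closest analogue we know is the theorem of Gekhtman, Gerasimov, Potyagailo and Yang \cite{GGPY21} that the Martin boundary of a group covers its Floyd boundary. Visibility of quasi-geodesics appears in work of Karlsson \cite{Kar03} on Floyd boundaries and of Bharali and Zimmer \cite{BZ17} on the Kobayashi metric.

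Necessity is the harder half. Given a sequence of escaping curves, we construct a bounded coefficient for which the Green function decays at an arbitrarily large exponential rate on the way to these curves. When $d\ge3$, the flux is drained to the boundary along a random forest of well separated conducting trees. The trees are reminiscent of those of Benjamini and Schramm \cite{BS97}, and the decay estimate is of Agmon type \cite{Agm82}.

Theorem \ref{t-main} is Euclidean and concerns the classical BHP, so it does not contain the theorem of \cite{Che24}. Some thickness assumption on the complement is natural here, since deleting a polar set changes the quasihyperbolic metric but not the bounded harmonic functions.

Section \ref{s-op} collects facts on elliptic operators and Green functions. Section \ref{s-vis} introduces visibility domains. Theorem \ref{t-main} is proved in Section \ref{s-proof} and Theorem \ref{t-ex} in Section \ref{s-ex}.

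\begin{notation}
We use the following conventions.
\begin{enumerate}
\item $B(x,r)$ is a Euclidean ball and $\delta(x)=\dist(x,\partial D)$. In Sections \ref{s-op}--\ref{s-proof} we rescale so that $\max\delta=1$, and fix $o\in D$ with $\delta(o)=1$.
\item $B_x=B(x,\delta(x)/4)$ and $u_*(x)=\inf_{B_x}u$.
\item The \emph{$k$-length} of a curve is $\int ds/\delta$, and curves are parametrized by it. The associated \emph{quasihyperbolic metric} is $k$, and $k_o=k(o,\cdot)$. The space $(D,k)$ is proper and geodesic \cite{GO79}. We have $k(x,y)\ge|\log(\delta(x)/\delta(y))|$ and $k(x,y)\ge\log(1+|x-y|/\delta(x))$, while $k(x,y)\le2|x-y|/\delta(x)$ if $|x-y|\le\delta(x)/2$.
\item The positive constants $c,C$ may change from line to line.
\end{enumerate}
\end{notation}

\section{Elliptic operators and Green functions}\label{s-op}

An operator $\cL=\Div(A\nabla\,\cdot\,)$ is \emph{uniformly elliptic} if $A$ is a measurable symmetric matrix field on $D$ with eigenvalues in a fixed compact subset of $(0,\infty)$. The words harmonic and superharmonic refer to $\cL$.

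\begin{definition}
The domain $D$ satisfies the \emph{capacity density condition} if the capacity of $\overline{B(\zeta,r)}\setminus D$ relative to $B(\zeta,2r)$ is at least $cr^{d-2}$ for all $\zeta\in\partial D$ and $0<r\le4$.
\end{definition}

We assume this condition until the end of Section \ref{s-proof}. We formulate the BHP essentially as in \cite{Aik08}.

\begin{definition}
For an open set $V\subset\R^d$, let $\mathcal H(V)$ consist of the positive superharmonic functions on $D$ that are harmonic in $D\cap V$ and tend to $0$ at each point of $\partial D\cap V$. The \emph{BHP holds} if for every open $V$ and compact $K\subset V$ there is $C$ such that
\[
\frac{u(x)}{v(x)}\le C\,\frac{u(y)}{v(y)}\qquad\text{for all }u,v\in\mathcal H(V)\text{ and }x,y\in K\cap D .
\]
\end{definition}

We use the following standard facts; see \cite{LSW63,HKM06}. The constants depend on $D$ and on the ellipticity.
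\begin{enumerate}
\item By the weak Harnack inequality, a positive superharmonic function satisfies
\begin{equation}\label{e-har}
u_*(x)\le C^{k(x,y)+1}u_*(y).
\end{equation}
If it is harmonic in $B(x,s\delta(x))$, then also $u(x)\le C_su_*(x)$.
\item There is $\alpha\in(0,1)$ with the following property. If $\zeta\in\partial D$, $r\le4$, and $u\ge0$ is harmonic in $D\cap B(\zeta,r)$ and vanishes on $\partial D\cap B(\zeta,r)$, then
\begin{equation}\label{e-hol}
u(x)\le C(|x-\zeta|/r)^\alpha\sup_{D\cap B(\zeta,r)}u .
\end{equation}
Such a function satisfies the Caccioppoli inequality up to the boundary.
\item Hardy's inequality holds \cite{Anc86}:
\begin{equation}\label{e-hardy}
\int_D\psi^2\delta^{-2}\le C\int_D|\nabla\psi|^2,\qquad \psi\in H^1_0(D).
\end{equation}
In particular, bounded functions that are Lipschitz for $k$ are multipliers of $H^1_0(D)$.
\item The Green function $g$ is symmetric, is bounded on $\{|x-y|\ge\varepsilon\}$, and satisfies $g(\cdot,y)\in\mathcal H(\R^d\setminus\{y\})$. If $d\ge3$, then $g(x,y)\le C|x-y|^{2-d}$, and the reverse inequality holds for $|x-y|\le\delta(y)/2$.
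\end{enumerate}

Both halves of the proof rest on the next lemma.

\begin{lemma}\label{l-O}
Let $y\in D$, $r=\delta(y)$ and $L\ge4$. Let $O$ be the component of $\{\delta>r/L\}\cap B(y,3r)$ containing $y$, and put $S=\partial O\cap\{\delta=r/L\}$. Then the $k$-diameter of $\overline O$ is bounded in terms of $d$ and $L$. The harmonic measure of $S$ in $O$, seen from $y$, is at least a constant $c_0\in(0,1)$ independent of $y$ and $L$.
\end{lemma}
\begin{proof}
The connected set $\overline O$ is covered by $CL^d$ balls of radius $r/(2L)$ centred in it. This gives the first claim.

Let $p$ be the harmonic measure of $D\cap\partial B(y,3r)$ in $D\cap B(y,3r)$, and let $\zeta\in\partial D$ be nearest to $y$. By \eqref{e-hol}, $p\le1/2$ at the point of $[y,\zeta]$ at distance $cr$ from $\zeta$. Harnack's inequality for $1-p$ in $B(y,r)$ gives $p(y)\le1-c_0$. By the maximum principle, $p(y)$ dominates the harmonic measure of $\partial O\setminus S$ in $O$.
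\end{proof}

Its first consequence is that $u\delta^{-\theta}$ grows along a suitable step of bounded length.

\begin{lemma}\label{l-grow}
There are $\theta\in(0,\alpha]$ and $R,c>0$ with the following property. If $u>0$ is harmonic near $D\cap\overline{B(y,3\delta(y))}$, then some $y'\in D$ satisfies
\[
|y'-y|\le3\delta(y),\qquad k(y,y')\le R,\qquad (u\delta^{-\theta})(y')\ge(1+c)(u\delta^{-\theta})(y).
\]
\end{lemma}
\begin{proof}
Choose $\theta$ with $(1-c_0)4^\theta\le1-c_0/2$, and then $L$ with $L^{-\theta}\le1/4$. Let $y'$ maximize $u\delta^{-\theta}$ on $\partial O$. Since $\delta=r/L$ on $S$ and $\delta\le4r$ on $\partial O$,
\[
u(y)\le (u\delta^{-\theta})(y')\,r^\theta\big(c_0L^{-\theta}+(1-c_0)4^\theta\big)\le(1-c_0/4)\,r^\theta(u\delta^{-\theta})(y').\qedhere
\]
\end{proof}

The second consequence is that there are many ways of moving towards the boundary.

\begin{lemma}\label{l-branch}
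If $d\ge3$, the set $S$ in Lemma \ref{l-O} contains at least $cL^{d-2+\alpha}$ points that are $r/(2L)$-separated. Here $c,\alpha>0$ depend only on $D$.
\end{lemma}
\begin{proof}
Take $\cL=\Delta$, and let $y_1,\dots,y_n$ be a maximal $r/(2L)$-separated subset of $S$. The superharmonic function $(r/L)^{d-2}\sum_jg(\cdot,y_j)$ is at least $c$ on $S$, hence at least $cc_0$ at $y$. Apply \eqref{e-hol} to $g(y,\cdot)$ in $B(\zeta_j,r/2)$, where $\zeta_j\in\partial D$ is nearest to $y_j$. This gives $g(y,y_j)\le Cr^{2-d}L^{-\alpha}$. Thus $cc_0\le CnL^{2-d-\alpha}$.
\end{proof}

\section{Visibility domain}\label{s-vis}

\begin{definition}
A curve is a \emph{$\lambda$-quasi-geodesic} if each of its subarcs, with endpoints $x,y$, has $k$-length at most $\lambda k(x,y)+\lambda$. We call $D$ a \emph{visibility domain} if, for all $\lambda\ge1$ and $\varepsilon>0$, some compact subset of $D$ meets every $\lambda$-quasi-geodesic of Euclidean diameter at least $\varepsilon$.
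\end{definition}

We shall work with a one-sided version of this condition. A curve $\gamma:[0,\ell]\to D$ is called \emph{$(\lambda,T)$-escaping} if
\[
k_o(\gamma(t))\ge T+t/\lambda\qquad\text{for all }t\in[0,\ell].
\]

\begin{lemma}\label{l-esc}
The following are equivalent.
\begin{enumerate}
\item $D$ is not a visibility domain.
\item There are $\lambda,\varepsilon$ such that, for every $T$, some $(\lambda,T)$-escaping curve has Euclidean diameter at least $\varepsilon$.
\item There are $\lambda,\varepsilon$ such that, for every $T$, some $(\lambda,T)$-escaping $\lambda$-quasi-geodesic of integer $k$-length has endpoints at Euclidean distance at least $\varepsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
Note that $\delta(x)\to0$ as $k_o(x)\to\infty$. Hence, for large $T$, an escaping curve of diameter at least $\varepsilon$ can be stopped at an integer time $n$ with $|\gamma(n)-\gamma(0)|\ge\varepsilon/4$.

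Assume (i), and take a $\lambda$-quasi-geodesic of diameter at least $\varepsilon$ on which $k_o\ge2T\ge1$. Split it at a point $y$ where $k_o$ is least. One of the two halves, call it $\gamma$ with $\gamma(0)=y$, has diameter at least $\varepsilon/2$. On this half,
\[
t\le\lambda\big(k_o(y)+k_o(\gamma(t))\big)+\lambda\le3\lambda k_o(\gamma(t)).
\]
So $\gamma$ is $(6\lambda,T)$-escaping, and (iii) follows. Clearly (iii) implies (ii).

Assume (ii), with $\lambda\ge1$, and let $\gamma$ and $n$ be as in the first paragraph. Consider paths from $\gamma(0)$ to $\gamma(n)$ made of two kinds of pieces. An arc $\gamma[i,i+1]$, in either direction, costs $1$. Any other rectifiable curve costs $2\lambda$ times its $k$-length. There is a cheapest path $\sigma$, and it consists of such arcs and of geodesics between points $\gamma(i)$.

Replace the part of $\sigma$ between two of its points $x,y$ by a geodesic. By minimality, that part has $k$-length at most $2\lambda k(x,y)+4\lambda$. So $\sigma$ is a $4\lambda$-quasi-geodesic. If $\sigma$ uses a geodesic between $\gamma(i)$ and $\gamma(j)$, with $i<j$, then
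\[
2\lambda k(\gamma(i),\gamma(j))\le j-i\le\lambda k_o(\gamma(j)).
\]
Hence $k_o\ge k_o(\gamma(j))/2$ on that geodesic, and $k_o\ge T/2$ on all of $\sigma$. This proves (i).
\end{proof}

\begin{remark}
Let $W(t)=\sup\{\delta(x):k_o(x)\ge t\}$. A $(\lambda,T)$-escaping curve has Euclidean length at most $\lambda\int_T^\infty W$. Thus $D$ is a visibility domain whenever $W$ is integrable. This covers bounded uniform and John domains, where $W$ decays exponentially.
\end{remark}

\begin{proof}[Proof of Corollary \ref{c-qc} from Theorem \ref{t-main}]
Let $f$ be the homeomorphism. By \cite[Theorem 3]{GO79}, $f$ and $f^{-1}$ send points at quasihyperbolic distance $s$ to points at distance at most $C(s+1)$. Given $\gamma$ as in Lemma \ref{l-esc}(iii), join the consecutive points $f(\gamma(i))$ by geodesics. The resulting curve is $(C\lambda,T/C-C)$-escaping in $D'$. Its diameter is bounded below, because $f^{-1}$ is uniformly continuous. So $D'$ fails to be a visibility domain if $D$ does, and the converse follows by symmetry.
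\end{proof}

\section{Proof of main result}\label{s-proof}

The implication (ii)$\Rightarrow$(iii) is trivial. We prove (i)$\Rightarrow$(ii) first, and then (iii)$\Rightarrow$(i).

\subsection{Visibility implies the boundary Harnack principle}

Let $D$ be a visibility domain and fix $\cL$. For a compact set $K$ and $\varepsilon>0$, write $K_j=\{\dist(\cdot,K)\le j\varepsilon\}$. We begin with a Carleson estimate.

\begin{lemma}\label{l-carl}
If $\dist(K,\R^d\setminus V)\ge4\varepsilon$ and $u\in\mathcal H(V)$, then $u\le C_\varepsilon u_*(o)$ on $K\cap D$. The constant does not depend on $K$, $V$ or $u$.
\end{lemma}
\begin{proof}
Normalize $u_*(o)=1$ and put $\Phi=u\delta^{-\theta}$. By \eqref{e-hol}, $\Phi$ is bounded on $K_2\cap D$. By \eqref{e-har} and the inequality $\delta\ge e^{-k_o}$,
\begin{equation}\label{e-Phi}
\Phi(y)\le C_\varepsilon C^{k_o(y)},\qquad y\in K_2\cap D.
\end{equation}
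Start from $y_0\in K\cap D$. As long as $y_i\in K_1$ and $\delta(y_i)\le\varepsilon/3$, let $y_{i+1}\in K_2$ be the point given by Lemma \ref{l-grow}. Then $\Phi(y_i)\ge(1+c)^i\Phi(y_0)$, so the procedure stops at some $y_n$. By \eqref{e-Phi},
\[
k_o(y_i)\ge c\,i+c\log\Phi(y_0)-C_\varepsilon,\qquad 0\le i\le n .
\]
If $\delta(y_n)>\varepsilon/3$, then $k_o(y_n)\le C_\varepsilon$, and this bounds $\Phi(y_0)$. Otherwise $|y_n-y_0|>\varepsilon$. Joining consecutive points by geodesics then gives a $(\lambda,T)$-escaping curve of diameter at least $\varepsilon$, where $\lambda$ depends only on $\cL$ and $D$, and $T=c\log\Phi(y_0)-C_\varepsilon$. Lemma \ref{l-esc} bounds $T$. Finally, $u\le\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}, (i)$\Rightarrow$(ii)]
Let $\dist(K,\R^d\setminus V)\ge8\varepsilon$, $u\in\mathcal H(V)$ and $G=\min(g(\cdot,o),1)$. It suffices to show that $u$ is comparable to $u_*(o)G$ on $K\cap D$. The bound $u\ge cu_*(o)G$ follows from the maximum principle in $D\setminus\overline{B_o}$.

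For the other bound, take a Lipschitz function $\chi$ equal to $1$ on $K_1$ and to $0$ off $K_2$. For $x\in K\cap D$, write $g_x=g(x,\cdot)$. The Green representation of $\chi u\in H^1_0(D)$ reads
\[
u(x)=\int_DA\nabla\chi\cdot(u\nabla g_x-g_x\nabla u).
\]
Put $E=\{\varepsilon/2\le\dist(\cdot,K)\le3\varepsilon\}$. The Caccioppoli inequality gives
\[
u(x)\le C\sup_{E\cap D}u\,\sup_{E\cap D}g_x .
\]
Apply Lemma \ref{l-carl} on $E$, both to $u$ and to $g_x\in\mathcal H(\R^d\setminus\{x\})$. We obtain
\[
u(x)\le Cu_*(o)(g_x)_*(o)\le Cu_*(o)G(x).\qedhere
\]
\end{proof}

\subsection{A separated forest}

We now build the set along which the coefficient will be large. By (ii) below, this set is well connected to the boundary. By (iii), it offers no essential shortcut to the prescribed points.

\begin{proposition}\label{p-forest}
Let $d\ge3$. There are $\beta\in(0,1)$ and $c,C>0$, depending only on $D$, with the following property. Let $(z_j)$ be points of $D$ with $\sum_je^{-ck_o(z_j)}<1$. Then there is a relatively closed set $H\subset D$ such that $h=k(\cdot,H)$ satisfies:
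\begin{enumerate}
\item $h\le C$ on $D$;
\item $\int_{\{h\le\beta/100\}}\psi^2\delta^{-2}\le C\int_{\{h\le\beta/10\}}|\nabla\psi|^2$ for all $\psi\in C_c^\infty(D)$;
\item every curve from $o$ to $z_j$ spends $k$-length at least $ck_o(z_j)-C$ in $\{h\ge\beta\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. The random forest.} Let $L$ be a large integer and $q=4L^{d-2}$. The \emph{nodes} of level $l\ge0$ will be points of $\{\delta=L^{-l}\}$, of two kinds. The \emph{roots} form a maximal $L^{-l}/2$-separated subset of this set, and $o$ is a root of level $0$. The \emph{non-roots} will be $10L^{-l}$-separated, and there are none of level $0$. A root and a non-root are different nodes even if they occupy the same point.

Suppose that level $l$ has been built. For each node $v$ of level $l$, Lemma \ref{l-branch} provides $cL^{d-2+\alpha}$ candidates in $\overline{B(v,3L^{-l})}\cap\{\delta=L^{-l-1}\}$. Treating the nodes in turn, select $16q$ candidates for each, so that all selected points are $10L^{-l-1}$-separated. Only $C_d$ nodes of level $l$ lie within $7L^{-l}$ of $v$, and each selected point excludes at most $C_d$ candidates of $v$. So the selection is possible once $cL^{d-2+\alpha}>16C_d^2q$. Fix such an $L$; from now on constants may depend on it.

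For each $v$, divide its selected points into $16$ numbered groups of size $q$. Draw one number uniformly at random, common to the whole level and independent of earlier draws. The points in the group with that number are the \emph{children} of $v$. The children are the non-roots of level $l+1$.

Each root, together with its descendants, forms a \emph{tree}; every node counts as its own descendant. A node and its child are at bounded $k$-distance, by Lemma \ref{l-O}. Moving from any point of $D$ towards a nearest boundary point shows that it lies within $k$-distance $1+\log L$ of a root. The descendants of a node of level $l$ lie within $4L^{-l}$ of it. Consequently:
\begin{equation}\label{e-sep}
\text{descendants of distinct non-roots of level $l$ are at least $2L^{-l}$ apart.}
\end{equation}
Say that $z$ is \emph{covered at level $l$} if $|z-v|<5L^{-l}$ for some non-root $v$ of level $l$. If it is not covered, then $z$ is at distance at least $L^{-l}$ from all descendants of these non-roots. Given the earlier draws, a fixed point is covered at level $l$ with probability at most $1/16$.

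\medskip
\emph{Step 2. Drawing the trees apart.} Join each node to its children by geodesics, and subdivide these into pieces of $k$-length at most $1/100$. A $k$-ball of radius $1$ contains boundedly many subdivision points, nodes included. Move these points one at a time, each by $k$-distance at most $1/100$, so that they become $\tau$-separated for $k$. A volume count shows that a fixed $\tau>0$ will do.

Now treat the pieces one at a time. Replace the piece with endpoints $p,p'$ by $[p,x]\cup[x,p']$, where $x\in B(p,\delta(p)/10)$. We require the new segments to stay at $k$-distance at least $\tau'$ from the subdivision points of other trees. We also require them to stay at $k$-distance at least $3\beta$ from the segments already drawn for other trees.

Only boundedly many points and segments are close enough to matter. A point rules out a proportion at most $C(\tau'/\tau)^{d-1}$ of the choices of $x$. An earlier segment is at distance at least $\tau'$ from $p$ and $p'$, so it rules out a proportion at most $C(\beta/\tau')^{d-2}$. Since $d\ge3$, there is an admissible $x$ if $\tau'$, and then $\beta$, are small enough.

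Let $H$ be the union of all the segments. Then (i) holds, and distinct drawn trees are at $k$-distance at least $3\beta$. Each drawn edge has bounded $k$-length and lies at bounded $k$-distance from its two nodes.

\medskip
\emph{Step 3. Proof of (ii).} Let $v$ be a node of level $l$, drawn at the point $\hat v$. Put $c_v=L^{-l(d-2)}$, and let $\psi_v$ be the mean of $\psi$ over $B(\hat v,\beta\delta(\hat v)/100)$. If $v'$ runs over the children of $v$, then $qc_{v'}=4c_v$, and so
\[
c_v\psi_v^2\le\tfrac12\sum_{v'}c_{v'}\big(\psi_{v'}^2+(\psi_v-\psi_{v'})^2\big).
\]
Summing over $v$ gives $\sum_vc_v\psi_v^2\le\sum_v\sum_{v'}c_{v'}(\psi_v-\psi_{v'})^2$.

Let $e$ be the drawn edge from $v$ to $v'$. The Poincar\'e inequality on a bounded chain of balls along $e$ gives
\[
c_{v'}(\psi_v-\psi_{v'})^2\le C\int_{\{k(\cdot,e)\le\beta/10\}}|\nabla\psi|^2
\]
and
\[
\int_{\{k(\cdot,e)\le\beta/100\}}\frac{\psi^2}{\delta^2}\le Cc_v\psi_v^2+C\int_{\{k(\cdot,e)\le\beta/10\}}|\nabla\psi|^2 .
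\]
These neighbourhoods have bounded overlap, and (ii) follows.

\medskip
\emph{Step 4. Chains of trees.} Suppose that a curve from $o$ to $z$ spends $k$-length $\ell$ in $\{h\ge\beta\}$. Cut it into at most $2\ell/\beta+1$ parts, each spending at most $\beta/2$ there. Each part meets the open $\beta$-neighbourhood of at most one drawn tree. Hence it stays at bounded $k$-distance from the nodes of a single tree.

After erasing loops we obtain distinct trees $\mathcal T_0,\dots,\mathcal T_n$, with $n\le C(\ell+1)$, such that $o$ is the root of $\mathcal T_0$. For a constant $R$, consecutive trees have \emph{contact nodes} at $k$-distance at most $R$, and $\mathcal T_n$ has a node within $k$-distance $R$ of $z$.

Write $m(x)=\lfloor\log_L(1/\delta(x))\rfloor$ and $m=m(z)$. Fix an integer $s\ge1$ such that
\[
k(x,x')\le R\quad\Longrightarrow\quad|m(x)-m(x')|\le s\ \text{ and }\ |x-x'|\le L^{s-m(x)} .
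\]
Let $l_i$ be the level of the root of $\mathcal T_i$. Thus $l_0=0$ and $l_n\le m+s$.

The contact nodes of $\mathcal T_i$ and $\mathcal T_{i+1}$ have levels within $2s+1$ of $j=\max(l_i,l_{i+1})+1$. The lower bound is immediate. For the upper bound, we may assume that both levels are at least $j$. Then \eqref{e-sep} puts the nodes at distance at least $2L^{-j}$, which forces their levels to be at most $j+s$. It follows that the two roots are at $k$-distance at most $C(|l_i-l_{i+1}|+1)$. Therefore
\begin{equation}\label{e-chain}
k_o(z)\le C\Big(n+1+m+\sum_{i<n}(l_i-l_{i+1})_+\Big).
\end{equation}

Fix $l\ge1$ and indices $i<j\le n+1$ such that $l_i<l\le l_t$ for all $i<t<j$. Suppose that one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $i+1<j\le n$ and $l_j<l$;
\item $j=n+1$, $l\le m-2s$, and $z$ is not covered at level $l$.
\end{enumerate}
We claim that
\begin{equation}\label{e-exc}
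\sum_{i<t<j}L^{l-l_t}\ge c .
\end{equation}
First, $i=n$ is impossible in case (b). Indeed, the node of $\mathcal T_n$ near $z$ would descend from a non-root of level $l$, and yet lie within $L^{s-m}<L^{-l}$ of $z$. So the sum is not empty.

The claim is clear if some $l_t$ in the sum is at most $l+s$. Otherwise, the node of $\mathcal T_i$ in contact with $\mathcal T_{i+1}$ has level greater than $l$, so it descends from a non-root of level $l$. In case (a), the same is true of the node of $\mathcal T_j$ in contact with $\mathcal T_{j-1}$, and the two nodes are at least $2L^{-l}$ apart by \eqref{e-sep}. In case (b), the first node is at least $L^{-l}$ from $z$. In both cases this distance is bridged by the trees $\mathcal T_t$, $i<t<j$. The nodes of $\mathcal T_t$ form a set of diameter at most $8L^{-l_t}$, and the two gaps next to it have size at most $L^{s-l_t}$. This proves \eqref{e-exc}.

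For fixed $l$, the index intervals in \eqref{e-exc} are disjoint. Moreover,
\[
\sum_{l\ge1}\ \sum_{t:\,l_t\ge l}L^{l-l_t}\le2(n+1).
\]
So there are at most $C(n+1)$ triples $(l,i,j)$ of type (a) or (b). The number of type (a) is $\sum_i(l_i-l_{i+1})_+$. The number of type (b) is the number of levels in $[1,m-2s]$ at which $z$ is not covered. Let $U(z)$ be the number of uncovered levels in $[1,m]$. With \eqref{e-chain}, we conclude that
\begin{equation}\label{e-two}
k_o(z)\le C_1\big(\ell+1+m(z)\big),\qquad U(z)\le C_1(\ell+1),
\end{equation}
where $C_1$ does not depend on the random draws.

\medskip
\emph{Step 5. Proof of (iii).} If $m(z_j)\le k_o(z_j)/(2C_1)$, the first inequality in \eqref{e-two} gives (iii). For any other $z_j$, write $m=m(z_j)$. Then
\[
\mathbb P\big(U(z_j)<m/2\big)\le2^m16^{-m/2}=2^{-m}\le2^{-k_o(z_j)/(2C_1)}.
\]
If $c\le(\log2)/(2C_1)$, the sum of these probabilities is less than $1$. Hence, for some outcome, $U(z_j)\ge m(z_j)/2\ge k_o(z_j)/(4C_1)$ for all these $z_j$. The second inequality in \eqref{e-two} now gives (iii).
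\end{proof}

A weight that falls steeply away from $H$ satisfies Hardy's inequality off $H$ with an arbitrarily small constant.

\begin{lemma}\label{l-fine}
Let $H$ be as above and $a_N=e^{-Nh}$. There is $C_*$, independent of $N$, such that for all large $N$,
\[
\int_{\{h\ge\beta\}}a_N\psi^2\delta^{-2}\le C_*N^{-2}\int_Da_N|\nabla\psi|^2,\qquad\psi\in H_0^1(D).
\]
\end{lemma}
\begin{proof}
We may assume that $\psi\in C_c^\infty(D)$. Put
\[
I(t)=\int_{\{h\ge t\}}a_N\psi^2\delta^{-2},\qquad E=\int_Da_N|\nabla\psi|^2,\qquad\rho=b/N,
\]
where $b$ is a dimensional constant to be chosen and $N$ is so large that $\rho\le\beta/200$.

Let $t\ge2\rho$. Cover $\{h\ge t\}$ by balls $Q=B(x,\rho\delta(x)/20)$, with $h(x)\ge t$, such that the concentric balls of one fifth the radius are disjoint. For each $x$, let $x'$ be the point at $k$-distance $\rho$ along a shortest path from $x$ to $H$. Put $Q'=B(x',\rho\delta(x')/20)$ and $Q^*=B(x,2\rho\delta(x))$. Then $Q\cup Q'\subset Q^*$, and the balls $Q^*$ have overlap at most $C_d$. The Poincar\'e inequality gives
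\[
\int_Q\psi^2\delta^{-2}\le C_d\int_{Q'}\psi^2\delta^{-2}+C_d\rho^2\int_{Q^*}|\nabla\psi|^2 .
\]
The ratio $a_N/a_N(x)$ is at most $e^{b/10}$ on $Q$, at least $e^{9b/10}$ on $Q'$, and at least $e^{-4b}$ on $Q^*$. Also $Q'\subset\{h\ge t-2\rho\}$. Sum over the balls, and choose $b$ so that the resulting factor $C_de^{-4b/5}$ is at most $e^{-b/2}\le1/2$. We get
\begin{equation}\label{e-it}
I(t)\le e^{-b/2}I(t-2\rho)+CN^{-2}E .
\end{equation}
Taking $t=2\rho$ and using Proposition \ref{p-forest}(ii), we find
\[
I(0)\le2\int_{\{h<2\rho\}}\psi^2\delta^{-2}+CN^{-2}E\le Ce^{N\beta/10}E .
\]
Now iterate \eqref{e-it} $\lfloor\beta/(2\rho)\rfloor$ times, starting from $t=\beta$. This yields $I(\beta)\le Ce^{-N\beta/4}I(0)+CN^{-2}E\le C_*N^{-2}E$.
\end{proof}

\subsection{Construction of the coefficient}

For the rest of this section, suppose that $D$ is not a visibility domain. Take $\lambda$ and $\varepsilon<1$ from Lemma \ref{l-esc}(iii). Passing to a sparse subsequence, we find $(\lambda,T_m)$-escaping $\lambda$-quasi-geodesics $\gamma_m:[0,\ell_m]\to D$, $m\ge1$, with $\ell_m\in\mathbb N$. Their endpoints $y_m=\gamma_m(0)$ and $x_m=\gamma_m(\ell_m)$ satisfy
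\[
|x_m-y_m|\ge\varepsilon,\qquad y_m\to\zeta\in\partial D .
\]
Put $\Sigma_m=\{k(\cdot,\gamma_m)\le1\}$ and $\Sigma=\bigcup_m\Sigma_m$. Let $R_m$ be the larger of $1$ and the maximum of $k_o$ on $\bigcup_{j<m}\Sigma_j$. We also arrange that
\begin{equation}\label{e-sparse}
T_m\ge mR_m+T_0 .
\end{equation}
Here $T_0\ge5$ is so large that, when $d\ge3$, Proposition \ref{p-forest} applies to the family of all points $\gamma_m(i)$ with integer $0\le i\le\ell_m$.

The next proposition produces a weight $F$ that grows along each $\gamma_m$ faster than the logarithm of any positive superharmonic function can.

\begin{proposition}\label{p-coef}
There are a uniformly elliptic operator $\cL=\Div(a\nabla\,\cdot\,)$, a function $F\ge0$ that is Lipschitz for $k$ with $F(o)=0$, and constants $\sigma,c,C>0$, such that:
\begin{enumerate}
\item $\int_{D\setminus\Sigma}a|\nabla F|^2\psi^2\le\frac14\int_Da|\nabla\psi|^2$ for all $\psi\in H_0^1(D)$;
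\item $F(\gamma_m(i))\ge cT_m+2\sigma i-C$;
\item $u_*(\gamma_m(i))\le Ce^{\sigma i}u(y_m)$ for every positive superharmonic function $u$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Case $d\ge3$.} Let $a=1$ on $\Sigma$ and $a=a_N$ elsewhere. Since $h$ is bounded, $\cL$ is uniformly elliptic, and $a\ge a_N$ on $D$. In each ball $B(\gamma_m(t),\delta(\gamma_m(t))/2)$ the operator is the Laplacian. So (iii) holds with $\sigma$ depending only on $d$, and in particular not on $N$.

Let $F_0(x)$ be the infimum, over curves from $o$ to $x$, of the $k$-length spent in $\{h\ge\beta\}$. Then $|\nabla F_0|\le1/\delta$, and $F_0$ is locally constant on $\{h<\beta\}$. Put $F=NF_0/(2\sqrt{C_*})$. Lemma \ref{l-fine} gives (i). Proposition \ref{p-forest}(iii) gives
\[
F(\gamma_m(i))\ge cN(T_m+i/\lambda)-CN,
\]
with $c$ independent of $N$. This is (ii) once $N\ge2\sigma\lambda/c$.

\emph{Case $d=2$.} Let $n$ be a large integer, and let $a=n^2$ on $\Sigma$ and $a=1$ elsewhere. By \eqref{e-hardy}, (i) holds for $F=c_1k_o$, with $c_1$ independent of $n$. Also $F(\gamma_m(i))\ge c_1T_m+c_1i/\lambda$. It remains to prove (iii) with $\sigma=C/n$, for then (ii) holds when $n$ is large.

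Let $\gamma'$ be a subarc of $\gamma_m$ of $k$-length at most $n$, and put
\[
\chi=\min\big(1,(2-k(\cdot,\gamma')/n)_+\big)\cdot\min\big(1,(2-k(\cdot,\gamma_m))_+\big).
\]
By \eqref{e-sparse}, the support of $\chi$ meets no $\Sigma_j$ with $j\ne m$. Thus $a|\nabla\chi|^2\le4\delta^{-2}$. As $\gamma_m$ is a quasi-geodesic, the support is covered by $Cn$ balls of $k$-radius $3$. The logarithmic Caccioppoli inequality gives
\[
n^2\int_{\{k(\cdot,\gamma')<1\}}|\nabla\log u|^2\le4\int_Da|\nabla\chi|^2\le Cn .
\]
Let $b_i$ be the mean of $\log u$ over $B_{\gamma_m(i)}$. By the Poincar\'e inequality, $|b_{i+1}-b_i|^2$ is at most a constant times the integral of $|\nabla\log u|^2$ over $\{k(\cdot,\gamma_m[i,i+1])<1\}$. These sets have overlap bounded in terms of $\lambda$. By the Cauchy--Schwarz inequality, $|b_i-b_j|\le C$ whenever $|i-j|\le n$. Finally, $u_*(\gamma_m(i))\le e^{b_i}$, and $e^{b_0}\le u(y_m)$ by Jensen's inequality and the super-mean-value property. This proves (iii).
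\end{proof}

\subsection{Failure of the boundary Harnack principle}

\begin{proof}[Proof of Theorem \ref{t-main}, (iii)$\Rightarrow$(i)]
Suppose that the BHP holds for the operator of Proposition \ref{p-coef}. Below, $n$ is large, $u=g(\cdot,x_n)$, and no constant depends on $n$.

Both $u$ and $g(\cdot,o)$ belong to $\mathcal H(B(\zeta,\varepsilon/2))$. Compare their ratio at $y_m$ with their ratio at a fixed point of $D\cap B(\zeta,\varepsilon/4)$, and use \eqref{e-har}. This gives
\begin{equation}\label{e-contra}
u(y_m)\le Cu_*(o)\qquad\text{for all }m\ge n .
\end{equation}

Let $\Omega=D\setminus\bigcup_{m\ge n}\Sigma_m$. Choose $C_2$ with $F\le C_2k_o$, and define
\[
f=(F-C_2R_n)_+,\qquad\chi=\min\Big(1,\big(2-k(\cdot,\textstyle\bigcup_{m\ge n}\gamma_m)\big)_+\Big),\qquad\psi=e^{-f}(1-\chi)u .
\]
Then $\psi\in H_0^1(\Omega)$, and $\psi=u$ on $B_o$. The function $f$ vanishes on $\Sigma_m$ for $m<n$. Writing $\|X\|^2=\int_\Omega a|X|^2$, we deduce from Proposition \ref{p-coef}(i) that $\|\psi\nabla f\|\le\frac12\|\nabla\psi\|$.

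In $\Omega$ the function $u=e^f\psi+\chi u$ is harmonic. Testing its equation with $e^{-f}\psi$ gives
\[
\|\nabla\psi\|^2-\|\psi\nabla f\|^2=-\int_\Omega ae^{-f}\nabla(\chi u)\cdot(\nabla\psi-\psi\nabla f).
\]
Hence $\|\nabla\psi\|\le2\|e^{-f}\nabla(\chi u)\|$.

The support of $\chi$ is covered by the $k$-balls of radius $3$ about the points $\gamma_m(i)$, $m\ge n$. Let $x\in\Omega$ lie in such a ball. Since $k(x,x_n)>1$, the function $u$ is harmonic in $B(x,\delta(x)/2)$. By the Harnack and Caccioppoli inequalities and \eqref{e-har},
\[
\int_{B_x}\big(|\nabla u|^2+u^2\delta^{-2}\big)\le Cu_*(\gamma_m(i))^2 .
\]
Now use \eqref{e-hardy}, then Proposition \ref{p-coef}(ii) and (iii), and then \eqref{e-contra}:
\begin{align*}
u_*(o)^2&\le C\|\nabla\psi\|^2\le C\sum_{m\ge n}\sum_{i=0}^{\ell_m}e^{-2f(\gamma_m(i))}u_*(\gamma_m(i))^2\\
&\le Cu_*(o)^2\sum_{m\ge n}e^{-2cT_m+2C_2R_n}\sum_{i\ge0}e^{-2\sigma i}.
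\end{align*}
By \eqref{e-sparse}, $T_m\ge mR_n$ for $m\ge n$. So the factor multiplying $u_*(o)^2$ tends to $0$ as $n\to\infty$, a contradiction.
\end{proof}

\section{Two borderline domains}\label{s-ex}

In this section $d=3$, $\cL=\Delta$ and $o=(0,0,1)$. The integer $\kappa$ ranges over $\kappa\ge\kappa_0$, with $\kappa_0$ large, and constants are independent of $\kappa$.

In each example we construct positive harmonic functions $u_\kappa\in C(\overline D)$ that vanish on $\partial D\setminus B(0,1/4)$, and points $y_\kappa\to(1,0,0)$, such that
\begin{equation}\label{e-goal}
u_\kappa(y_\kappa)/u_\kappa(o)\to\infty .
\end{equation}
This disproves the BHP. Indeed, the BHP for the pair $u_\kappa,u_{\kappa_0}$ near $(1,0,0)$, together with Harnack's inequality, would bound this ratio.

\subsection{Twisted H\"older domains}

Following \cite{BB91}, a bounded domain is a \emph{twisted H\"older domain of order $\alpha$} if some continuous $\rho:D\to(0,\infty)$ has these three properties:
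\begin{enumerate}
\item $\rho\le C\delta^\alpha$;
\item $B(x,C\rho(x))\setminus D$ has capacity at least $c\rho(x)^{d-2}$;
\item every $x$ is joined to $o$ by a rectifiable arc on which $\rho(y)\ge c(\rho(x)+\ell)$, where $\ell$ is the Euclidean length of the arc from $x$ to $y$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{t-ex}(i)]
Write $w=w(x_1)=e^{\kappa(x_1-2)}$. Define a channel and a neck by
\begin{align*}
P_\kappa&=\{0<x_1<1,\ |x_2-1/\kappa|<w,\ -3w<x_3<-w\},\\
N_\kappa&=\{0<x_1<1,\ |x_2-1/\kappa|<w^2,\ -w\le x_3\le0\}.
\end{align*}
Let $D$ be the union of the box $(-2,2)^2\times(0,2)$ and all the sets $P_\kappa\cup N_\kappa$. Note that $e^{-2\kappa}\le w\le e^{-\kappa}$ and $w'\le\kappa e^{-\kappa}$. The complement of $D$ occupies a fixed proportion of every ball centred on $\partial D$.

Put $\rho=\min(\delta^{1/2},w)$ in the channels and $\rho=\delta^{1/2}$ elsewhere. This function is continuous, because $\delta\le w^2$ in the necks. Since $c\delta\le\rho\le\delta^{1/2}$, properties (i) and (ii) hold with $\alpha=1/2$.

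From a point $x$ of a channel or neck, move away from the walls and then climb through the middle of the neck. This arc has length $O(w)$, and along it $\delta\ge c\min(\delta(x)+\ell,w^2)$. Hence $\rho\ge c(\rho(x)+\ell)$ along it, because $\rho(x)\le Cw$. From a point $x'$ of the box there is an arc to $o$ on which $\delta\ge c(\delta(x')+\ell)$. Concatenating these arcs gives (iii).

Let $w_0=w(0)$ and $p=(0,1/\kappa,-2w_0)$. Let $u_\kappa$ be harmonic in $D$, with continuous boundary values in $[0,1]$ that equal $1$ on $B(p,w_0/4)$ and $0$ off $B(p,w_0/2)$. Put
\[
y_\kappa=(1-w(1),1/\kappa,-2w(1)),\qquad
S=\{x\in P_\kappa:\dist(x,\partial P_\kappa)\ge w^2\text{ or }|x-p|\le w_0/2\}.
\]
A point $z\in P_\kappa$ with $\dist(z,\partial P_\kappa)\ge w(z_1)^2$ is joined to $y_\kappa$ by a Harnack chain of length at most
\[
C\kappa+C\int_{z_1}^1\frac{ds}{w(s)}\le\frac{C}{\kappa w(z_1)}.
\]
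Also $u_\kappa\le1\le Cu_\kappa(p+(w_0,0,0))$. Therefore
\[
u_\kappa(z)\le\exp\Big(\frac C{\kappa w(z_1)}\Big)u_\kappa(y_\kappa),\qquad z\in S .
\]

Cover $S$ by at most $e^{C\kappa}$ balls $B(z,w(z_1)^2)$ with $z\in S$. Fix one of them and write $w=w(z_1)$. Every point of $(D\setminus S)\cap B(z,w/4)$ lies within $Cw^2$ of $\partial D$. So Brownian motion started at such a point leaves $D$, with probability at least $c$, before moving a distance $C'w^2$.

To hit $S$ for the first time in $B(z,w^2)$, Brownian motion from $o$ must cross the annulus $w^2<|x-z|<w/4$ inside $D\setminus S$. By the strong Markov property, this has probability at most $e^{-c/w}$. Stopping the motion on $S$, we obtain
\[
\frac{u_\kappa(o)}{u_\kappa(y_\kappa)}\le e^{C\kappa}\sup_{0<w\le e^{-\kappa}}\exp\Big(-\frac cw+\frac C{\kappa w}\Big)\le\exp\Big(C\kappa-\frac c2e^\kappa\Big).
\]
This proves \eqref{e-goal}.
\end{proof}

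\subsection{Domains above continuous graphs}

A graph domain cannot have necks. We use deep grooves instead, and replace Harnack chains by explicit barriers.

\begin{proof}[Proof of Theorem \ref{t-ex}(ii)]
Put $X=e^\kappa$, $M=X^2$ and $\epsilon=1/M$. On $\{|x_2-1/\kappa|<1/\kappa\}$ introduce the coordinates
\[
\xi+i\eta=M\exp\big(-\kappa(x_1+i(x_2-1/\kappa))\big),\qquad t=\kappa x_3+\tfrac{4\pi}3 .
\]
In these coordinates,
\begin{equation}\label{e-lap}
\kappa^{-2}\Delta=(\xi^2+\eta^2)(\partial_\xi^2+\partial_\eta^2)+\partial_t^2 .
\end{equation}
The planar sets $P_\kappa=\{X-1<\xi<M+1,\ |\eta|<\pi/2+\epsilon\}$ have width $O(e^{-\kappa})$ in the $x_2$ direction, so they are disjoint. Define
\[
\varphi=-\frac8\kappa\min\big\{1,\ \xi-X+1,\ M+1-\xi,\ M(\tfrac\pi2-|\eta|)+1\big\}\quad\text{on }P_\kappa,
\]
and $\varphi=0$ off $\bigcup_\kappa P_\kappa$. Let
\[
D=\{x:(x_1,x_2)\in(-2,2)^2,\ \varphi(x_1,x_2)<x_3<2\}.
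\]
The $\kappa$-th groove contributes at most $C\min(1/\kappa,e^{4\kappa}s)\le C/\log(1/s)$ to the modulus of continuity of $\varphi$ at distance $s\le1/2$. So $D$ is of the required type. Each boundary point has an exterior cone, since $\varphi$ is locally Lipschitz off $\{x_2=0\}$ and vanishes on $\{x_2\le0\}$. Hence $D$ is regular.

\emph{Lower barrier.} Let $v=e^\xi\cos\eta$, and define
\[
\underline u=\big(v^{1+\epsilon}\sin(-t)-e^{(1+\epsilon)X}\big)_+
\]
on the part of the $\kappa$-th groove where $\xi>X$, $|\eta|<\pi/2$ and $-\pi<t<0$. Extend it by zero to the rest of $D$. On that part,
\[
(\partial_\xi^2+\partial_\eta^2)v^{1+\epsilon}\ge\epsilon v^{1+\epsilon}\quad\text{and}\quad\epsilon\xi^2\ge1 .
\]
By \eqref{e-lap}, $\underline u$ is subharmonic in $D$. It extends continuously to $\overline D$. Because $8>7\pi/3$, it vanishes on $\partial D$ except where $\xi>M$, and those points lie in $B(0,1/4)$.

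Let $u_\kappa$ be the harmonic function with boundary values $\underline u$. Let $y_\kappa$ be the point with $\xi=2X$, $\eta=0$ and $t=-\pi/2$. Then $y_\kappa\to(1,0,0)$, and
\[
u_\kappa(y_\kappa)\ge\underline u(y_\kappa)\ge e^X .
\]

\emph{Upper barrier.} Let $b=1-\epsilon$, so that $b|\eta|<\pi/2$ on $P_\kappa$. Let $\vartheta(t)=1$ for $t\le0$, and $\vartheta(t)=\cos(t/2)$ for $0\le t\le4\pi/3$. In the groove, consider the positive $C^1$ function
\[
\overline u=\cos(b\eta)\exp\big(b\xi\vartheta(t)\big).
\]
It is harmonic for $t<0$. For $0<t<4\pi/3$, \eqref{e-lap} gives
\[
\frac{\Delta\overline u}{\kappa^2\overline u}\le-\frac34b^2\xi^2\sin^2\frac t2-\frac{b\xi}4\cos\frac t2\le0 .
\]
For the last inequality, note that $\sin^2(t/2)\ge3/4$ wherever the cosine is negative, and that $\xi$ is large. Moreover,
\[
\underline u\le e^{2\epsilon\xi}\,\overline u\le e^3\,\overline u .
\]

Take a smooth function $\chi(t)\in[0,1]$ equal to $1$ for $t\le\pi$ and to $0$ for $t\ge5\pi/4$. Extend $\chi\overline u$ by zero to $D$. For $t\ge\pi$ we have $\overline u\le1$ and $|\partial_t\overline u|\le M$. Thus $\Delta(\chi\overline u)\le C\kappa^2M$ in $D$. It follows that
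\[
e^3\chi\overline u+C\kappa^2M(16-|x|^2)
\]
is superharmonic and dominates $\underline u$, and hence it dominates $u_\kappa$. Evaluating at $o$, we conclude that
\[
u_\kappa(o)\le C\kappa^2e^{2\kappa},\qquad\text{whereas}\qquad u_\kappa(y_\kappa)\ge\exp(e^\kappa).
\]
This proves \eqref{e-goal}.
\end{proof}

\end{document}
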